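# Nucleation and large gaps in spatial birth–death processes: the sharp surface term in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine, to second order, the nucleation time of the continuum Widom–Rowlinson model under birth–death dynamics, in every dimension $d\ge2$ and for every smooth, positively curved, symmetric grain. The time is asymptotically exponential. The logarithm of its mean is a volume term of order $\beta$, minus a surface term of order $\beta^{(d-1)/(d+1)}$ that is proportional to the affine surface area of the grain. The same surface term governs the appearance of a large gap in the dynamic Poisson process. For discs we prove the moderate deviation asymptotics conjectured by den Hollander, Jansen, Kotecký and Pulvirenti, and we identify the constant through a quartic oscillator.

## 1. Introduction

Foxall and Soubrier [1] studied particles born on $[0,1]$ at a high rate $\beta$ and dying at rate one. They showed that the time until a large gap of length $w$ appears is asymptotically exponential, with mean asymptotic to $e^{\beta w}/(\beta^2w(1-w))$. In that problem the particles do not interact and the gap has no shape. We treat gaps with a free, fluctuating boundary in dimension $d\ge2$, and the interacting problem in which a new phase nucleates inside such a gap.

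### 1.1 The models

Let $B\subset\mathbb R^d$ be an origin-symmetric convex body whose boundary $\Sigma$ is smooth, with Gauss curvature $\mathcal K>0$. Its affine surface area is $\Omega=\int_\Sigma\mathcal K^{1/(d+1)}dS$. Distances on the torus $\mathbb T=(\mathbb R/L\mathbb Z)^d$ are measured in the norm $\|\cdot\|$ with unit ball $B$. Write $B_s$ for the closed ball of radius $s$ about $0$ in $\mathbb T$, empty if $s<0$. For compact $G\subset\mathbb T$ put
$$h(G)=G+B,\qquad V(G)=|h(G)|,\qquad U(G)=|\mathbb T|-V(G).$$
Thus $U$ is the volume of the set of centres of empty translates of $B$.

Fix $r>0$ and set
$$R=r+1,\qquad \kappa=(R/r)^{d-1},\qquad\lambda=\kappa\beta .$$
Every $\kappa>1$ arises from exactly one $r$. We consider three processes of red configurations $\eta$ and blue configurations $\gamma$. In each, every particle dies at rate one.

* **Free process.** Red particles are born with intensity $\beta$. The process starts from its stationary law, the Poisson law $\Pi_\beta$. This is the process of [1].
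* **Two-species Widom–Rowlinson dynamics** [4]. Red and blue particles are born with intensities $\beta$ and $\lambda$, but a birth within distance $1$ of the other colour is suppressed. Initially $\gamma=\emptyset$ and $\eta\sim\Pi_\beta$. Blue is the stable phase, but it can only appear in the gaps of red.
* **Heat-bath Widom–Rowlinson dynamics.** There are only blue particles, born with intensity $\lambda e^{-\beta(V(\gamma\cup x)-V(\gamma))}dx$. Initially $\gamma=\emptyset$. This describes a supersaturated vapour at inverse temperature $\beta$.

In the last two, the *crossover time* $\tau$ is the first time that $h(\gamma)=\mathbb T$.

Let $\mathcal L_\lambda=\sum_n\frac{\lambda^n}{n!}dx_1\cdots dx_n$. The two-species dynamics is reversible for the finite measure
$$\mu(d\gamma,d\eta)=\mathbf 1\{\eta\cap h(\gamma)=\emptyset\}\,\mathcal L_\lambda(d\gamma)\,\Pi_\beta(d\eta).$$
The heat-bath dynamics is reversible for its blue marginal $e^{-\beta V}\mathcal L_\lambda$. Note that $\mu(\gamma=\emptyset)=1$.

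We assume throughout that the critical droplet does not feel the periodic boundary:

**(T)** *$RB$ embeds in $\mathbb T$, and the only compact sets $G$ with $|G|\ge|B_r|$ and $V(G)\le|B_R|$ are the translates of $B_r$.*

This holds if $L>3R^d\operatorname{diam}B$, where the diameter is Euclidean (see §2.1). For the unit disc it holds if $L>4$ and $R<L/\pi+1/2$, by the isoperimetric theorem in [2, §1.4]. That is the full range considered in [2].

### 1.2 Previous results

The closest work is by den Hollander, Jansen, Kotecký and Pulvirenti [2]. It concerns the equilibrium measure for discs in the plane. They prove a large deviation principle at speed $\beta$, and show that for large $C$,
$$o(1)\le\frac{\log\mu\big(|V-\pi R^2|\le C\beta^{-2/3}\big)+\beta\pi R}{2\pi(\beta rR^2)^{1/3}}\le\tau^*+o(1),\qquad\tau^*\approx1.6. \tag{1.1}$$
They conjecture that the ratio converges to a constant given by a transfer operator, and derive this from three unproved conditions.

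They also announce companion papers on those conditions and on the planar crossover time. To my knowledge these have not appeared. The extension to higher dimensions and convex grains is presented in [3] as work in progress of den Hollander, Kotecký and Yogeshwaran. The idea of an Arrhenius law with a surface entropy correction for this model is due to these authors.

### 1.3 Results

Put $m=d-1$ and $\alpha=(d-1)/(d+1)$. Our constant comes from a flat model in $\mathbb R^m\times\mathbb R$. A blue point $(x,u)$ and a red point $(y,v)$ are in *flat conflict* if $u-v\ge\frac12|x-y|^2$. Let $q_n(X,Y)$ be the probability that independent Poisson processes of intensity $n$, blue on $X$ and red on $Y$, have no flat conflict. For a cube $Q\subset\mathbb R^m$ define
$$\varrho_Q(x)=\tfrac12\operatorname{dist}(x,Q^c)^2,\qquad X_Q=\{x\in Q,\ u\le\varrho_Q(x)\},\qquad Y_Q=\{y\in Q,\ v\ge-\varrho_Q(y)\},$$
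$$\mathsf s_n(Q)=2n\int_Q\varrho_Q+\log q_n(X_Q,Y_Q),\qquad c_d=\sup_Q\frac{\mathsf s_1(Q)}{|Q|}.$$
Distances in the flat model are Euclidean. We will see that $0<c_d<\infty$. Finally set
$$\Phi_*=|B|R^{d-1},\qquad N=(\beta rR^d)^{\alpha},\qquad \Gamma=\beta\Phi_*-c_d\,\Omega N .$$
All limits are as $\beta\to\infty$.

**Theorem 1 (nucleation).** *For both Widom–Rowlinson dynamics,*
$$\mathbb E\tau=\exp\Big\{\beta|B|R^{d-1}-\big(c_d+o(1)\big)\,\Omega\,(\beta rR^d)^{\frac{d-1}{d+1}}\Big\},$$
*and $\tau/\mathbb E\tau$ converges in law to $\mathrm{Exp}(1)$. Just before $V(\gamma)$ first exceeds $|B_R|$, the Hausdorff distance from $h(\gamma)$ to the nearest translate of $B_R$ tends to zero in probability.*

**Theorem 2 (large gaps).** *Let $\tau'$ be the first time that $U(\eta)\ge|B_r|$ in the free process. Then $\tau'/\mathbb E\tau'$ converges in law to $\mathrm{Exp}(1)$. Both $\mathbb E\tau'$ and $1/\Pi_\beta(U\ge|B_r|)$ equal*
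$$\exp\{\beta|B|R^d-(c_d+o(1))\,\Omega N\}.$$

**Theorem 3 (critical droplet).** *For every $C>0$,*
$$\mu\big(\big|V(\gamma)-|B_R|\big|\le C\beta^{-2/(d+1)}\big)=e^{-\Gamma+o(N)}.$$
*In particular, the ratio in (1.1) converges to $c_2$.*

For $(t,s)\in(0,\infty)\times\mathbb R$ put
$$a=\frac st-\frac t2,\qquad b=\frac st+\frac t2,\qquad w_c(t,s)=e^{-ct-t^3/24-s^2/(2t)}.$$
Let $\mathbf K_c$ be the operator on $L^2(dt\,ds)$ with kernel $\sqrt{w_c(t,s)}\,\mathbf 1\{a'<b\}\sqrt{w_c(t',s')}$.

**Theorem 4 (the planar constant).** *The constant $c_2$ is the unique $c$ for which $\mathbf K_c$ has spectral radius one. It is also the unique $c>0$ for which*
$$-\frac{d^2}{dx^2}+\frac14\Big(\frac{x^2}2+c\Big)^2+\frac32x$$
*has lowest eigenvalue zero on $L^2(\mathbb R)$.*

The operator $\mathbf K_c$ is the operator $\mathbf K_{p,0}$ of [2, §1.5] with $p=-c$. The conjectured constant is written there as $\tau^*-p^*$, where $p^*$ gives principal eigenvalue one. This agrees with Theorem 4 if $p$ is measured from $-\tau^*$. Read literally, it would exceed the upper bound in (1.1).

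We do not determine the prefactor hidden in $o(N)$, and we do not treat non-smooth grains.

**Method.** Section 3 constructs a path over the barrier that retains the full surface entropy. Section 4 proves the matching bound. Metric entropy lets us fix the interface up to a large multiple of its microscopic width at negligible cost. An exact shear symmetry of the flat model then removes the local tilt, and Hilbert's form of the Brunn–Minkowski inequality shows that tilting gains nothing. Section 5 rules out other deep traps.

Parabolic scaling limits of this kind appear in [2] and for random polytopes [12]. We also use Fuglede's expansion for nearly spherical sets [10] and the blow-up method of Fonseca and Müller [11].

## 2. Preliminaries

Set
$$\sigma=rR,\qquad\ell=(\beta R^m\sigma)^{-1/(d+1)},\qquad\zeta=\sigma\ell^2 .$$
Then $\lambda r^m=\beta R^m$ and $N=\ell^{-m}=\beta R^m\zeta$. The lengths $\ell$ and $\zeta$ are the tangential and normal scales of the interface.

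A blue and a red point of $\mathbb T$ *conflict* if their distance is at most $1$. In either model, the probability that two Poisson processes have no conflict decreases when the intensities increase. Its logarithm changes by at most the $L^1$ distance between the intensities, since one can require the added points to be absent.

The map $(x,u)\mapsto(tx,t^2u)$ preserves flat conflicts. Hence
$$\mathsf s_n(Q)=\mathsf s_1(n^{1/(d+1)}Q)\le c_d\,n^\alpha|Q|. \tag{2.1}$$
At unit intensity, the event that all blue heights are negative and all red heights positive has probability $e^{-2\int\varrho_Q}$. It is conflict-free, and other conflict-free configurations have positive probability. So $\mathsf s_1(Q)>0$ and $c_d>0$.

### 2.1 Geometry

**Condition (T).** If $V(G)\le|B_R|$, a maximal subset of $G$ with mutual distances greater than $2$ has at most $R^d$ points. So $h(G)$ is covered by that many translates of $3B$. If $L>3R^d\operatorname{diam}B$, no coordinate projection of $h(G)$ is onto, and $h(G)$ lifts to $\mathbb R^d$. The equality case of the Brunn–Minkowski inequality then gives (T).

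In the Hausdorff topology, $|G|$ is upper semicontinuous. Also $V(G)$ is lower semicontinuous, because $\{\operatorname{dist}(\cdot,G)=1\}$ has no density points and is therefore null. By compactness, (T) implies:

**(T′)** *If $|G|\ge|B_r|-o(1)$ and $V(G)\le|B_R|+o(1)$, then $G$ is within Hausdorff distance $o(1)$ of a translate of $B_r$.*

**Polar coordinates.** Write points as $a\theta$ with $a\ge0$ and $\theta\in\Sigma$. Lebesgue measure is $a^m\,da\,d\theta$, where $d\theta=(\theta\cdot\mathbf n)\,dS$ and $\mathbf n$ is the outer unit normal. Integrals and $L^2$ norms on $\Sigma$ refer to $d\theta$, whose total mass is $|\Sigma|=d|B|$.

Up to a null set, $\mathbb T$ is the Voronoi cell of $0$, which is star-shaped. Hence $s^{-m}\frac d{ds}|B_s|$ is non-increasing. It follows that
$$\Phi(s)=|B_{s+1}|-\kappa|B_s|$$
increases strictly on $[-1,r]$, decreases strictly just after $r$, and is non-increasing on $[r,\infty)$. Its maximum is $\Phi(r)=\Phi_*$, and $\Phi(0)=|B|$.

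**The centro-affine metric.** Give $\Sigma$ the Riemannian metric $D^2\|\cdot\|=\mathrm{II}/(\theta\cdot\mathbf n)$, with distance $\mathsf d$ and gradient $\nabla$. For the Euclidean ball this is the round metric. The density of $d\theta$ with respect to Riemannian volume is $J=(\theta\cdot\mathbf n)^{(d+1)/2}\mathcal K^{-1/2}$, so
$$\int_\Sigma J^{\alpha-1}d\theta=\Omega. \tag{2.2}$$

For $a$ near $r$ and $b$ near $R$, Taylor expansion gives
$$\|b\theta'-a\theta\|=b-a+\frac{ab}{2(b-a)}\mathsf d^2+O(\mathsf d^3),\qquad\mathsf d=\mathsf d(\theta,\theta').$$
By strict convexity, the left side exceeds $b-a$ whenever $\theta\ne\theta'$. So for each $\varepsilon>0$ there is $\varepsilon_1\in(0,\varepsilon)$ such that $(R+\varepsilon_1)B$ embeds in $\mathbb T$ and, for $|u|,|v|\le\varepsilon_1$,
$$u-v\ge(1+\varepsilon)\frac{\sigma\mathsf d^2}2\ \Longrightarrow\ (r+u)\theta\text{ and }(R+v)\theta'\text{ conflict}\ \Longrightarrow\ u-v\ge\frac{\sigma\mathsf d^2}{2(1+\varepsilon)}. \tag{2.3}$$

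A *patch* at $\theta_0$ is the image of a closed cube centred at $0$ under normal coordinates at $\theta_0$. It is *$\varepsilon$-flat* if, on the doubled cube, the chart is $(1+\varepsilon)$-bi-Lipschitz and the density of $d\theta$ is within a factor $1+\varepsilon$ of $J(\theta_0)$. All small patches are $\varepsilon$-flat, and Vitali's covering theorem applies to them.

**Hilbert's inequality** (see [6, §5] and [7]). If $g\in H^1(\Sigma)$ and $\int g=0$, then
$$\|\nabla g\|_2^2\ge m\|g\|_2^2, \tag{2.4}$$
with equality exactly for $g=(z\cdot\mathbf n)/(\theta\cdot\mathbf n)$, $z\in\mathbb R^d$. For the Euclidean ball this is the Poincaré inequality on the sphere.

For these extremal functions, the divergence theorem gives $\int g\,\theta\,d\theta=|B|z$. By Rellich's theorem there is therefore $m'>m$ such that
$$\|\nabla g\|_2^2\ge m'\|g\|_2^2\qquad\text{if }\int g=0\text{ and }\int g\,\theta=0. \tag{2.5}$$

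### 2.2 Coarse graining

**Lemma 5.** *For $\varepsilon\in(0,1)$, the finite subsets of $\mathbb T$ can be partitioned into at most $\exp(C\varepsilon^{-m/2})$ measurable classes with the following property. For a class $\mathcal C$, let $G$ be the closure of $\bigcup_{\gamma\in\mathcal C}\gamma$ and let $H=\bigcap_{\gamma\in\mathcal C}h(\gamma)$. Then for all $\gamma\in\mathcal C$,*
$$G\subset\gamma+\tfrac14B,\qquad h(G)\subset\gamma+(1+\varepsilon)B,\qquad|h(G)\setminus H|\le C\varepsilon .$$

*Proof.* Partition $\mathbb T$ into finitely many cubes of $\|\cdot\|$-diameter at most $1/4$. For $x$ in a cube, let $\rho_x$ be the radial function of $x+B$ about the centre of that cube. These functions on the unit sphere are bounded in $C^2$. So for a large constant $C_0$, each $\rho_x+C_0$ is the support function of a convex body.

The same then holds for $C_0+\max\rho_x$, where $x$ ranges over the points of $\gamma$ in the cube. Here $\max\rho_x$ is the radial function of the union of their grains.

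By Bronshtein's theorem [5], the support functions of convex bodies in a fixed ball of $\mathbb R^d$ are covered by $\exp(C\varepsilon^{-m/2})$ sup-norm balls of radius $c\varepsilon$. Classify $\gamma$ by which cubes it occupies and, for each of them, by the first ball containing its function. Within a class, the unions belonging to one cube lie between two closed star-shaped sets whose radial functions differ by $2c\varepsilon$. For small $c$ this gives all three claims. ∎

We call $\varepsilon$ the *precision*. At precision $K\zeta$ there are at most $\exp(CK^{-m/2}N)$ classes. Each satisfies $\mathcal L_\lambda(\mathcal C)\le e^{\lambda|G|}$.

### 2.3 Dirichlet form

View $\xi=(\gamma,\eta)$ as a subset of $\mathbb T\times\{\text{blue},\text{red}\}$. Let $\nu$ be the measure with density $\lambda$ on the blue copy and $\beta$ on the red copy. The Dirichlet form of the two-species dynamics is
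$$\mathcal E(f)=\int\sum_{x\in\xi}\big(f(\xi)-f(\xi\setminus x)\big)^2\mu(d\xi).$$
Restricted to functions of $\gamma$, it is the form of the heat-bath dynamics. So the inequalities below apply to both.

**Lemma 6.** *For every Borel set $\Lambda\subset\mathbb T\times\{\text{blue},\text{red}\}$,*
$$\int\big(f(\xi)-f(\xi\setminus\Lambda)\big)^2d\mu\le e^{\nu(\Lambda)}\mathcal E(f).$$

*Proof.* Fix the configuration $\xi_0$ outside $\Lambda$, and let $\xi_k=\xi_0\cup\{x_1,\dots,x_k\}$. Let $I_k$ be the $\nu^k$-integral of $(f(\xi_k)-f(\xi_{k-1}))^2$ over those $(x_1,\dots,x_k)\in\Lambda^k$ for which $\xi_k$ is conflict-free. Subsets of conflict-free sets are conflict-free. By Cauchy–Schwarz, the contribution of $\xi_0$ to the left side is at most
$$\sum_n\frac n{n!}\sum_{k\le n}\nu(\Lambda)^{n-k}I_k\le e^{\nu(\Lambda)}\sum_k\frac{I_k}{(k-1)!}.$$
The last sum is the contribution of $\xi_0$ to $\mathcal E(f)$ from deaths in $\Lambda$. ∎

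Consequently, if probability measures $\pi,\pi'\le D\mu$ give $\xi\setminus\Lambda$ the same law, then
$$(\pi f-\pi'f)^2\le4De^{\nu(\Lambda)}\mathcal E(f). \tag{2.6}$$

Put $W(v)=\mathcal L_\lambda(V\le v)$ and $p_\beta=\Pi_\beta(U\ge|B_r|)$. The marginals of $\mu$ are $e^{-\beta V}\mathcal L_\lambda$ and $e^{\lambda U}\Pi_\beta$. Mecke's formula [9] therefore gives
$$\mathcal E(\mathbf 1\{V(\gamma)\le v\})\le\lambda|\mathbb T|e^{-\beta v}W(v),\qquad\mathcal E(\mathbf 1\{U(\eta)<|B_r|\})\le\beta|\mathbb T|e^{\lambda|B_r|}p_\beta. \tag{2.7}$$

## 3. Crossing the barrier

Let $\pi_0=\delta_\emptyset\otimes\Pi_\beta$ and $\pi_1=\Pi_\lambda\otimes\delta_\emptyset$ be the pure red and pure blue phases.

**Proposition 7.** *For every cube $Q\subset\mathbb R^m$, uniformly in $f\in L^2(\mu)$,*
$$(\pi_0f-\pi_1f)^2\le\exp\Big\{\beta\Phi_*-\frac{\mathsf s_1(Q)}{|Q|}\Omega N+o(N)\Big\}\,\mathcal E(f).$$

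*Proof.* For $X,Y\subset\mathbb T$ let $Z(X,Y)=\mu(\gamma\subset X,\ \eta\subset Y)$, and let $\pi_{X,Y}$ be $\mu$ conditioned on this event. Then $\pi_{X,Y}\le\mu/Z(X,Y)$. We join $\pi_0$ to $\pi_1$ by a chain of such measures and apply (2.6) to each step. Fix $\varepsilon>0$. Constants may depend on $Q$, and those in $O(\varepsilon)$ do not depend on $\varepsilon$.

*Cells.* Choose finitely many disjoint $\varepsilon$-flat patches, at points $\theta_j$, that cover $\Sigma$ up to measure $\varepsilon$. Put $n_j=J(\theta_j)\ell^{-d-1}$. Tile the $j$th coordinate cube, up to volume $o(1)$, by open translates of $n_j^{-1/(d+1)}Q$. Call their images *cells*. By (2.2) there are $(\Omega+O(\varepsilon))N/|Q|$ cells.

On each cell let $\varrho$ be half the squared coordinate distance to its boundary. Put $\varrho=0$ elsewhere. Then $\varrho=O(\zeta)$. If $\theta,\theta'$ are not in a common cell, a geodesic between them must reach the boundary of any cell containing either point. Hence
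$$\varrho(\theta)+\varrho(\theta')\le\tfrac12(1+\varepsilon)^2\mathsf d(\theta,\theta')^2. \tag{3.1}$$

*Decorated pairs.* Let $\delta=1/\beta$, $\sigma_*=\sigma/(1+\varepsilon)^3$ and $|s-r|\le\varepsilon_1/2$. Let $t:\Sigma\to\{s,s+\delta\}$ be constant on each cell and on the complement of the cells. Define
$$X=\{a\theta:a\le t(\theta)+\sigma_*\varrho(\theta)\},\qquad Y=\mathbb T\setminus\{b\theta:b\le t(\theta)+1+\delta-\sigma_*\varrho(\theta)\}.$$
Introduce heights by $a=t(\theta)+\sigma_*u$ and $b=t(\theta')+1+\delta+\sigma_*v$. Then $u\le\varrho(\theta)$ on $X$ and $v>-\varrho(\theta')$ on $Y$.

Suppose that $a\theta\in X$ and $b\theta'\in Y$ conflict. Then $b-a\le1$, so both heights are $O(\zeta)$ and (2.3) applies. Since $1+a-b\le\sigma_*(u-v)$, it gives
$$u-v\ge\tfrac12(1+\varepsilon)^2\mathsf d(\theta,\theta')^2.$$
By (3.1), the two points lie over the same cell. They are in flat conflict in its coordinates, and $|u|,|v|$ are at most the maximum of $\varrho$ on that cell. Call the parts of $X$ and $Y$ over the cell with heights in this range its *active zone*.

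Thus $\pi_{X,Y}$ is a product of one conditioned Poisson law for each active zone and a free Poisson law on the rest of $X$ and $Y$.

Each active zone has $\nu$-measure $O(1)$. In its coordinates both intensities are $n_j(1+O(\varepsilon))$. By (2.1), its log-probability of no conflict is at least $\mathsf s_1(Q)-2n_j\int\varrho-O(\varepsilon)$, where the integral is over the cell in coordinates. Also
$$\lambda|X|-\beta|\mathbb T\setminus Y|=-\beta\Phi(s)+O(1)+\sum_{\text{cells}}\Big(2n_j\int\varrho+O(\varepsilon)\Big).$$
Adding these contributions gives
$$\log Z(X,Y)\ge-\beta\Phi(s)+\Big(\frac{\mathsf s_1(Q)}{|Q|}\Omega-O(\varepsilon)\Big)N. \tag{3.2}$$

*The chain.* A *plain pair* is $(B_s,\mathbb T\setminus B_{s+1})$. It has no conflicts, and $Z=e^{-\beta\Phi(s)}$. Start from the plain pair with $s=-1$, which gives $\pi_0$, and proceed as follows.

1. Increase $s$ in steps of $\delta$ to $s_-=r-\varepsilon_1/3+O(\delta)$.
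2. Switch to the decorated pair with $t\equiv s_-$.
3. Raise $t$ by $\delta$ on one cell at a time, and then on the complement of the cells. Repeat until $t\equiv s_+=r+\varepsilon_1/3+O(\delta)$.
4. Switch to the plain pair at $s_+$. Increase $s$ in steps of $\delta$ until $B_s=\mathbb T$, which gives $\pi_1$.

There are $O(\beta N)$ steps.

In stage 3, consecutive measures agree outside a set of $\nu$-measure $O(1)$. This set consists of the changes in $X$ and $Y$, together with the old and new active zones of the raised cell, if there is one. For these steps use (3.2) and $\Phi(s)\le\Phi_*$.

In the other stages, consecutive measures agree outside a blue and a red annulus of width $O(\zeta)$, so $\nu(\Lambda)=O(N)$. There $\log Z\ge-\beta(\Phi_*-c)-O(N)$, with $c=c(\varepsilon)>0$. Since $N=o(\beta)$, these steps cost less.

Sum the square roots of (2.6) along the chain and let $\varepsilon\to0$. ∎

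Apply the proposition to $f=\mathbf 1\{V\le|B_R|\}$, for which $\pi_0f=1$ and $\pi_1f\to0$. Take a large torus. By the lifting argument of §2.1 and Brunn–Minkowski, every class at precision $\zeta$ that meets $\{V\le|B_R|\}$ has $|G|\le|B_r|+C\zeta$. So (2.7) gives $\mathcal E(f)\le e^{-\beta\Phi_*+CN}$, with $C$ independent of $Q$. This proves $c_d<\infty$.

Return to any torus satisfying (T). Optimising over $Q$ gives
$$(\pi_0f-\pi_1f)^2\le e^{\Gamma+o(N)}\mathcal E(f). \tag{3.3}$$
For both indicators in (2.7), $\pi_0f-\pi_1f\to1$. Hence, uniformly for $v$ near $|B_R|$,
$$e^{-\beta v}W(v)\ge e^{-\Gamma+o(N)},\qquad e^{\lambda|B_r|}p_\beta\ge e^{-\Gamma+o(N)}. \tag{3.4}$$

## 4. The weight of the barrier

We begin with a consequence of the definition of $c_d$.

**Lemma 8.** *Let $Q'\subset Q$ be cubes and $t>0$. Let $\tilde\phi,\tilde\psi$ be bounded measurable functions on $Q$ with*
$$\tilde\phi(x)-\tilde\psi(y)\le\tfrac12|x-y|^2,\qquad\tilde\phi\le\varrho_Q,\qquad\tilde\psi-t\mathbf 1_{Q'}\ge-\varrho_Q.$$
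*Let $X'=\{x\in Q',\ \tilde\phi-t<u<\tilde\phi\}$ and $Y'=\{y\in Q',\ \tilde\psi-t<v<\tilde\psi\}$. Then*
$$\log q_n(X',Y')\le c_dn^\alpha|Q|+n\Big(\int_Q(\tilde\psi-\tilde\phi)-t|Q'|+t|Q\setminus Q'|\Big).$$

*Proof.* Let $X=\{u<\tilde\phi-t\mathbf 1_{Q\setminus Q'}\}\subset X_Q$ and $Y=\{v>\tilde\psi-t\mathbf 1_{Q'}\}\subset Y_Q$. Every flat conflict between $X$ and $Y$ is between $X'$ and $Y'$. Hence
$$q_n(X_Q,Y_Q)\ge e^{-n|X_Q\setminus X|-n|Y_Q\setminus Y|}\,q_n(X',Y').$$
Now apply (2.1). ∎

**Proposition 9.** *Fix $K,A\ge1$. Uniformly over classes $\mathcal C$ at precision $K\zeta$ that satisfy*
$$|G|\ge|B_r|-A\zeta,\qquad V(G)\le|B_R|+A\zeta, \tag{4.1}$$
*we have $\mu(\gamma\in\mathcal C)\le e^{-\Gamma+o(N)}$.*

*Proof.* Take any sequence $\beta\to\infty$ and any such classes. It suffices to prove the bound along a subsequence.

**Step 1: radial graphs.** By (T′), $G$ is close to a ball. Put the origin at the barycentre of $S=h(G)$. For some $\delta\to0$ we have $G\subset B_{r+\delta}$ and $B_r\subset G+\delta B$. Hence $B_{R-\delta}\subset S\subset B_{R+\delta}$.

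Let $y=(R+\psi(\theta))\theta$ be the outermost point of $S$ in direction $\theta$, so that $|\psi|\le\delta$. Suppose $x\in G$ and $\|y-x\|\le1+\delta'$ with $0\le\delta'=o(1)$. Strict convexity gives $x=r\theta+o(1)$, so $\|y-\theta-x\|\le1/4$. By convexity,
$$\|y-t\theta-x\|\le1+\delta'-3t/4\qquad(0\le t\le1).$$

Taking $\delta'=0$ shows that $S=\{b\theta:b\le R+\psi(\theta)\}$, and that the points with strict inequality are interior. Since $S$ is closed, $\psi$ is continuous.

For $\gamma\in\mathcal C$, Lemma 5 lets us take $x\in\gamma$ and $\delta'=K\zeta$. It also gives $h(\gamma)\supset B_{r+1/2}$. So, with $k=2K$,
$$h(\gamma)\supset S':=\{b\theta:b\le R+\psi(\theta)-k\zeta\}\qquad\text{for all }\gamma\in\mathcal C.$$

Choose $\sigma'=\sigma+o(1)$ so that the first implication in (2.3) holds for $|u|,|v|\le2\delta$, with $\sigma'$ in place of $(1+\varepsilon)\sigma$. Define
$$\phi_t(\theta)=\min_{\theta'}\Big\{\psi(\theta')+\frac{\sigma'}{2t}\mathsf d(\theta,\theta')^2\Big\},\qquad\phi=\phi_1,\qquad F=\{a\theta:a\le r+\phi(\theta)\}.$$
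Then $-\delta\le\phi\le\psi$. Also $G\subset F$, since a point of $G\setminus F$ would be within distance $1$ of a point outside $S$.

Let $\mathsf q$ be the probability of no conflict between Poisson processes of intensity $\lambda$ on $F$ and $\beta$ on $S\setminus S'$. For $\gamma\in\mathcal C$ we have $V(\gamma)=|S'|+|h(\gamma)\cap(S\setminus S')|$. Therefore
$$\log\mu(\gamma\in\mathcal C)\le\lambda|F|-\beta|S|+(k|\Sigma|+o(1))N+\log\mathsf q. \tag{4.2}$$

**Step 2: compactness.** Put $E=\int(\psi-\phi)$. The Hopf–Lax function $\phi_t(\theta)$ is locally Lipschitz for $t>0$. At a point of differentiability whose minimiser is at distance $\mathsf d$, we have $\partial_t\phi_t=-\sigma'\mathsf d^2/(2t^2)$ and $|\nabla\phi_t|\le\sigma'\mathsf d/t$. Thus $\int_0^1\|\nabla\phi_t\|_2^2\,dt\le2\sigma'E$. For some $t\in(0,1]$, the function $w=\phi_t$ therefore satisfies
$$\phi\le w\le\psi,\qquad\|\nabla w\|_2^2\le2\sigma'E .$$
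We also have $\|\psi-\phi\|_2^2\le2\delta E$.

Let $\Delta=E+\|w\|_2^2$, which tends to zero. Expanding in polar coordinates,
$$\frac{|F|-|B_r|}{r^m}=\int\phi+\frac m{2r}\|w\|_2^2+o(\Delta),\qquad\frac{|S|-|B_R|}{R^m}=\int\psi+\frac m{2R}\|w\|_2^2+o(\Delta). \tag{4.3}$$
By (4.1), the first expression is at least $-C\zeta$ and the second is at most $C\zeta$. Since $1/r-1/R=1/\sigma$, it follows that
$$\int w=O(\zeta+\Delta),\qquad E-\frac m{2\sigma}\|w\|_2^2\le C\zeta+o(\Delta).$$

The barycentre condition $\int(R+\psi)^{d+1}\theta=0$ gives $\int w\,\theta=O(\zeta+\Delta)$. Subtract from $w$ an affine function of $\theta$, with coefficients $O(\zeta+\Delta)$, so that (2.5) applies. This yields
$$\|w\|_2^2\le\frac{2\sigma}{m'}E+o(\zeta+\Delta).$$
As $m'>m$, the last two displays imply $\Delta=O(\zeta)$.

So $w/(\sigma\ell)$ is bounded in $H^1$. Along a subsequence it converges in $L^2$ to some $g\in H^1$ with $\int g=0$. The functions $\phi/(\sigma\ell)$ and $\psi/(\sigma\ell)$ have the same $L^2$ limit. By (4.3),
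$$\lambda|F|-\beta|S|=-\beta\Phi_*+N\Big(-\frac E\zeta+\frac m2\|g\|_2^2+o(1)\Big). \tag{4.4}$$
It remains to prove
$$\log\mathsf q\le N\Big(c_d\Omega-k|\Sigma|+\frac E\zeta-\frac12\|\nabla g\|_2^2+o(1)\Big). \tag{4.5}$$
Indeed, (4.2), (4.4), (4.5) and Hilbert's inequality (2.4) give the proposition.

**Step 3: a local estimate.** For a patch $P$, let $\mathsf q(P)$ be the probability of no conflict among the points with directions in $P$. Fix a small $\varepsilon>0$. We claim that for almost every $\theta_0$, every sufficiently small patch $P$ at $\theta_0$ satisfies, for all large $\beta$,
$$\frac{\log\mathsf q(P)}N\le\int_P\Big(c_dJ^{\alpha-1}-k+\frac{\psi-\phi}\zeta-\frac12|\nabla g|^2+C\varepsilon(1+|\nabla g|^2)\Big)d\theta. \tag{4.6}$$
Here $C$ does not depend on $\varepsilon$, $\theta_0$ or $P$.

Work in normal coordinates at $\theta_0$, so that $P$ is a cube $Q$ of side $s$. Put $\iota=(1+\varepsilon)^{-4}$. Almost every $\theta_0$ is a Lebesgue point of $|\nabla g|^2$ and a point of $L^2$-differentiability of $g$ [8, Ch. 6]. At such a point there is an affine function $g_0$, with gradient $p=\iota\nabla g(\theta_0)$, such that
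$$\int_{2Q}(\iota g-g_0)^2dx=o(s^{m+2})\qquad(s\to0). \tag{4.7}$$

*Flattening.* Let $P$ be $\varepsilon$-flat. Measure heights above the radii $r$ and $R$ in units of $\sigma/\iota$. The two graphs become $a=\iota\phi/\sigma$ and $b=\iota\psi/\sigma$, and $S\setminus S'$ has thickness $t=\iota k\ell^2$. For large $\beta$:

* both intensities near the graphs are at least $n=J(\theta_0)\ell^{-d-1}$;
* near the graphs, a flat conflict implies a conflict;
* $a(x)-b(y)\le(\frac12-\frac\varepsilon4)|x-y|^2$ on $2Q$, by the definition of $\phi$.

*Removing the tilt.* Map blue and red points by
$$(x,u)\mapsto(x,\ u-\ell g_0(x)),\qquad(y,v)\mapsto\big(y+\ell p,\ v-\ell g_0(y)-\tfrac12\ell^2|p|^2\big).$$
These maps preserve volume and the quantity $u-v-\frac12|x-y|^2$. Write
$$y'=y+\ell p,\qquad\hat a=a-\ell g_0,\qquad\hat b=b-\ell g_0-\tfrac12\ell^2|p|^2.$$
Then $\hat a(x)-\hat b(y)\le\frac12|x-y'|^2-\frac\varepsilon4|x-y|^2$.

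*Cutting off.* Let $0\le\chi\le1$ equal $1$ on $(1-2\varepsilon)Q$ and $0$ outside $(1-\varepsilon)Q$, with Lipschitz constant $M\le C/(\varepsilon s)$. With $z=\min(|x-y|,|x-y'|)$,
$$\begin{aligned}\chi(x)\hat a(x)-\chi(y)\hat b(y)&=\chi(x)\big(\hat a(x)-\hat b(y)\big)+\big(\chi(x)-\chi(y)\big)\hat b(y)\\&\le\tfrac12|x-y'|^2-\tfrac\varepsilon4z^2+M(z+\ell|p|)\,|\hat b(y)|\\&\le\tfrac12|x-y'|^2+\omega(y),\end{aligned}$$
where $\omega=M^2\hat b^2/\varepsilon+M\ell|p||\hat b|$. Now $\hat b/\ell\to\iota g-g_0$ in $L^2(2Q)$. By (4.7), if $s$ is small and then $\beta$ is large,
$$\int_{2Q}\omega\le\varepsilon\ell^2|Q|.$$

Define, on $Q$,
$$\tilde\phi(x)=\chi(x)\hat a(x),\qquad\tilde\psi(y')=\chi(y)\hat b(y)+\omega(y),$$
and let $Q'=(1-3\varepsilon)Q$. The first hypothesis of Lemma 8 has just been checked. The other two hold for large $\beta$, because $\hat a$, $\hat b$ and $t$ tend to zero uniformly, $\omega\ge0$, and $\varrho_Q$ is bounded away from zero near the support of $\chi$.

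The band $X'$ of Lemma 8 is the image of part of $F$ over $P$. The band $Y'$, once lowered by $\omega$, is the image of part of $S\setminus S'$ over $P$. Lowering it changes $\log q_n$ by at most $2n\int_{2Q}\omega$. Since $n\ell^2=J(\theta_0)N$ and $n^\alpha=J(\theta_0)^\alpha N$, Lemma 8 gives
$$\frac{\log\mathsf q(P)}{J(\theta_0)N}\le c_dJ(\theta_0)^{\alpha-1}|Q|+\int_Q\chi\Big(\iota\,\frac{\psi-\phi}\zeta-\frac{|p|^2}2\Big)dx+3\varepsilon|Q|-\iota k|Q'|+\iota k|Q\setminus Q'| .$$
This implies (4.6), since $\psi\ge\phi$, the patch is $\varepsilon$-flat, and $\theta_0$ is a Lebesgue point.

**Step 4: summation.** By Vitali's theorem, finitely many disjoint patches satisfying (4.6) cover $\Sigma$ up to a set on which $\int(1+|\nabla g|^2)\le\varepsilon$. Independence gives $\mathsf q\le\prod_P\mathsf q(P)$. Sum (4.6), use $\psi\ge\phi$ on the uncovered set, and apply (2.2). Letting $\beta\to\infty$ and then $\varepsilon\to0$ proves (4.5). ∎

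**Corollary 10.** *For every $A$, uniformly for $\big|v-|B_R|\big|\le A\zeta$,*
$$e^{-\beta v}W(v)=e^{-\Gamma+o(N)}.$$
*Also $e^{\lambda|B_r|}p_\beta=e^{-\Gamma+o(N)}$.*

*Proof.* The lower bounds are (3.4). For the upper bounds we use classes at precision $K\zeta$. There are at most $\exp(CK^{-m/2}N)$ of them, and we let $K\to\infty$ last. So it suffices to bound the contribution of each class.

A class meeting $\{V\le v\}$ has $V(G)\le v+CK\zeta$. Its contribution to $e^{-\beta v}W(v)$ is at most
$$\min\{e^{\lambda|G|-\beta v},\ \mu(\gamma\in\mathcal C)\}.$$
If $|G|<|B_r|-A\zeta$, the first term is at most $e^{-\beta\Phi_*}\le e^{-\Gamma}$. Otherwise Proposition 9 bounds the second.

For each $\eta$ with $U(\eta)\ge|B_r|$, choose measurably a set $D(\eta)\subset\mathbb T\setminus h(\eta)$ of volume $|B_r|$. Then
$$e^{\lambda|B_r|}p_\beta=\mu\big(U(\eta)\ge|B_r|,\ \gamma\subset D(\eta)\big).$$
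Take $A$ large, depending on $K$. Given $\eta$, the classes with $|G|<|B_r|-A\zeta$ carry a fraction at most $e^{CN-\lambda A\zeta}\le1/2$ of this mass, so we may discard them. A class with $V(G)>|B_R|+A\zeta$ has $|H|\ge|B_R|$, and contributes at most
$$e^{\lambda|B_r|}\,\Pi_\beta(\eta\cap H=\emptyset)\le e^{-\beta\Phi_*}.$$
Proposition 9 applies to all remaining classes. ∎

## 5. There are no other deep traps

**Proposition 11.** *For large $\beta$, every $f$ that vanishes on $\{h(\gamma)=\mathbb T\}$ satisfies*
$$\int_{\gamma\ne\emptyset}f^2\,d\mu\le e^{\beta(\Phi_*-|B|/2)}\,\mathcal E(f).$$

*Proof.* Fix a small $\delta>0$. Finitely many balls of radius $\delta$ cover $\mathbb T$. By translation, it suffices to estimate the integral over $\{\gamma\cap B_\delta\ne\emptyset\}$. On this event $B_{1-\delta}$ contains no red point.

Start from $\xi$ distributed as $\mu$, and resample the following blocks in turn, each from its conditional law under $\mu$. Block $0$ is the red shell $B_1\setminus B_{1-\delta}$. Block $i\ge1$ consists of the blue shell $X_i$ and the red shell $Y_i$, where
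$$X_i=B_{i\delta}\setminus B_{(i-1)\delta},\qquad Y_i=B_{1+i\delta}\setminus B_{1+(i-1)\delta}.$$
Stop when $B_{i\delta}=\mathbb T$, and call the result $\xi'$. Each step preserves $\mu$ and changes a set of $\nu$-measure at most $C\beta\delta$. By Lemma 6, the joint measure of $(\xi,\xi')$ satisfies
$$\int\big(f(\xi)-f(\xi')\big)^2\le C_\delta e^{C\beta\delta}\mathcal E(f). \tag{5.1}$$

Suppose $\gamma\cap B_\delta\neq\emptyset$, and call a step successful if it leaves its red shell empty. Step $0$ succeeds with probability at least $e^{-C\beta\delta}$. If all earlier steps succeeded, any blue configuration in $X_i$ is allowed together with an empty $Y_i$. The conditional partition function of block $i$ is at most
$$Z_i=\int_{\gamma\subset X_i}e^{\beta|Y_i\setminus h(\gamma)|}\,\mathcal L_\lambda(d\gamma).$$
So the conditional law of $\xi'$ is at least $p\,\pi_1$, where $p=e^{-C\beta\delta}\prod_ie^{\lambda|X_i|}/Z_i$.

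By Lemma 5 at precision $\zeta$,
$$\log Z_i-\lambda|X_i|\le\beta\sup_G\big(|Y_i\setminus h(G)|-\kappa|X_i\setminus G|\big)+O(N).$$
In the Voronoi cell of $0$, the map $(s+1)\theta\mapsto s\theta$ sends $Y_i\setminus h(G)$ injectively into $X_i\setminus G$, with Jacobian $(s/(s+1))^m$. The supremum is therefore at most
$$|\Sigma|\int_{(i-1)\delta}^{i\delta}\big((s+1)^m-\kappa s^m\big)_+\,ds.$$
These bounds sum to $\Phi(r)-\Phi(0)=\Phi_*-|B|$. Thus $p\ge e^{-\beta(\Phi_*-|B|+C\delta)}$ for large $\beta$.

Finally, $f=0$ with $\pi_1$-probability at least $1/2$. So the left side of (5.1) is at least $\frac p2\int_{\gamma\cap B_\delta\ne\emptyset}f^2d\mu$. Choosing $\delta$ small completes the proof. ∎

## 6. Proofs of Theorems 1–3

All three processes are non-explosive, since their total birth rates are bounded. When a process is killed on a target set, its generator is self-adjoint, and its form is the Dirichlet form restricted to functions vanishing on the target.

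**Lemma 12.** *Consider such a process, reversible for a measure of total mass at most $e^{C\beta}$. Start it with density $\mathbf 1_0$, the indicator of a set of measure one, and let $\tau$ be the hitting time of the target. Suppose that all $f$ vanishing on the target satisfy*
$$\|f-\langle f,\mathbf 1_0\rangle\mathbf 1_0\|_2^2\le T\,\mathcal E(f),\qquad\|f\|_2^2\le T_+\,\mathcal E(f).$$
*Suppose also that $\mathbb P(\tau\le t)\le o(1)+t/T_-$ uniformly in $t$, and that $\beta^2T=o(T_-)$. Then $\tau/\mathbb E\tau\Rightarrow\mathrm{Exp}(1)$, and*
$$(1-o(1))\,T_-\le\mathbb E\tau\le(1+o(1))\,T_+ .$$

*Proof.* By the first inequality, the spectral subspace of minus the killed generator for $[0,1/T)$ has dimension at most one. Hence
$$\mathbb P(\tau>t)=ae^{-\vartheta t}+O(e^{C\beta-t/T})$$
for some $a$ and $\vartheta$, and the second inequality gives $\vartheta\ge1/T_+$.

At $t_1=\beta^2T$ and at $2t_1$, the error tends to zero and the left side tends to one. So $a\to1$ and $\vartheta t_1\to0$. It follows that $\vartheta\tau\Rightarrow\mathrm{Exp}(1)$. Integrating over $t\ge t_1$ gives $\vartheta\,\mathbb E\tau\to1$.

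Finally, $1-e^{-x}\le x\liminf 1/(\vartheta T_-)$ for every $x>0$. Letting $x\to0$ gives the lower bound. ∎

**Proof of Theorem 1.** Take $\mathbf 1_0=\mathbf 1\{\gamma=\emptyset\}$, so that $\langle f,\mathbf 1_0\rangle=\pi_0f$. On $\{\gamma=\emptyset\}$ we have the Poisson Poincaré inequality $\operatorname{Var}_{\pi_0}f\le\mathcal E(f)$ [9, Ch. 18]. Together with Proposition 11, it gives the first hypothesis of Lemma 12, with $T=1+e^{\beta(\Phi_*-|B|/2)}$.

Next, $|\pi_1f|\le e^{-(\kappa-1)\beta|\mathbb T|/2}\|f\|_2$. Combining this with (3.3) and the first hypothesis gives the second, with $T_+=e^{\Gamma+o(N)}$.

The initial law is at most $\mu$, and hence so is the law at every time. The expected number of jumps out of $\{V\le|B_R|\}$ by time $t$ is therefore at most $t\,\mathcal E(\mathbf 1\{V\le|B_R|\})$. Such a jump must occur by time $\tau$. By (2.7) and Corollary 10 we may take $T_-=e^{\Gamma+o(N)}$. Lemma 12 now gives the mean and the limit law.

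For the last assertion, fix $\varepsilon>0$. Consider configurations with $V\le|B_R|$ for which $h(\gamma)$ is $\varepsilon$-far from every translate of $B_R$. By (T′), their classes at precision $\zeta$ have $|G|\le|B_r|-c$ for some $c>0$. As in (2.7), jumps from these configurations into $\{V>|B_R|\}$ occur at rate at most $e^{-\beta\Phi_*-\lambda c+O(N)}$. With probability tending to one, no such jump occurs before time $\beta\,\mathbb E\tau$, and $\tau\le\beta\,\mathbb E\tau$. ∎

**Proof of Theorem 2.** Since $\Phi_*+\kappa|B_r|=|B_R|$, Corollary 10 gives the formula for $p_\beta$.

Apply Lemma 12 with the measure $\Pi_\beta$ and $\mathbf 1_0=1$. The Poincaré inequality gives $T=1$. If $f$ vanishes on the target, then $\operatorname{Var}f\ge p_\beta\|f\|_2^2$, so we may take $T_+=1/p_\beta$. The stationary entrance rate into the target equals the exit rate, and exits occur only through births. Thus $\mathbb P(\tau'\le t)\le p_\beta(1+\beta|\mathbb T|t)$. Since $\log\beta=o(N)$, the theorem follows. ∎

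**Proof of Theorem 3.** Fix $a>0$ and let $v=|B_R|+O(\zeta)$. By Corollary 10,
$$W(v+a\zeta)-W(v)=e^{\beta(v+a\zeta)-\Gamma+o(N)}.$$
So $\mu(v<V\le v+a\zeta)$ lies between $e^{-\Gamma+o(N)}$ and $e^{-\Gamma+a\beta\zeta+o(N)}$. For small $a$, the window in the theorem contains one such interval and is covered by a bounded number of them. Since $\beta\zeta\le N$, letting $a\to0$ completes the proof. ∎

## 7. Proof of Theorem 4

Here $m=1$. Put $Z(M)=e^{\mathsf s_1([0,M])}$. Restricting the points over $[0,M+M']$ to the regions of the two subintervals shows that $Z(M+M')\ge Z(M)Z(M')$. Also $Z\ge1$. Hence $M^{-1}\log Z(M)\to c_2$.

**An exact formula.** Add the points $(0,0)$ and $(M,0)$ to the blue process. On $[0,M]$ let
$$\psi(y)=\max_{(x,u)\text{ blue}}\big\{u-\tfrac12(x-y)^2\big\},\qquad\phi(x)=\min_{y\in[0,M]}\big\{\psi(y)+\tfrac12(x-y)^2\big\}.$$
Let $(x_i,u_i)$, with $0=x_0<\dots<x_n=M$, be the points whose parabolas appear in $\psi$. Let $0<y_1<\dots<y_n<M$ be the breakpoints.

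All other blue points must lie below $\phi$, and all red points must lie above $\psi$. By Mecke's formula, $Z(M)$ is the integral of $e^{-\int(\psi-\phi)}$ over all such sequences, summed over $n$.

Put $t_i=x_i-x_{i-1}$ and $s_i=u_i-u_{i-1}$. In the notation of §1.3, $a_i=x_{i-1}-y_i$ and $b_i=x_i-y_i$. The constraints on the sequence are therefore
$$a_1<0,\qquad a_{i+1}<b_i,\qquad b_n>0. \tag{7.1}$$
Follow the staircase from $(0,0)$ to $(M,M)$ through the points $(x_{i-1},y_i)$ and $(x_i,y_i)$. Along it, $d\phi=(x-y)\,dx$ and $d\psi=(x-y)\,dy$. Integration by parts gives
$$\int(\psi-\phi)=\int(x-y)(x\,dx-y\,dy)=\frac12\int(x-y)^2dx=\sum_i\frac{b_i^3-a_i^3}6=\sum_i\Big(\frac{t_i^3}{24}+\frac{s_i^2}{2t_i}\Big).$$

Let $z_n(s)$ be the integral of $\prod_{i\le n}w_c(t_i,s_i)$ over $t_1,\dots,t_n,s_1,\dots,s_{n-1}$, subject to (7.1) and $\sum s_i=s$. We have shown that
$$\int_0^\infty e^{-cM}Z(M)\,dM=\sum_nz_n(0). \tag{7.2}$$

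**The transfer operator.** Let $\Theta(c)$ be the spectral radius of the Hilbert–Schmidt operator $\mathbf K_c$. Dropping the end constraints and those on the last step gives $z_n(0)\le C\|\mathbf K_c^{n-2}\|$. So (7.2) is finite if $\Theta(c)<1$.

The kernel of $\mathbf K_c^2$ is strictly positive. By Jentzsch's theorem [13, V.6], $\Theta(c)^2>0$ is a simple, strictly dominant eigenvalue of $\mathbf K_c^2$, with positive left and right eigenfunctions. Hence $\int z_n\ge C^{-1}\Theta(c)^n$ for large odd $n$.

Since $\int e^{|s|}z_n(s)\,ds\le C^n$, the mass of $z_n$ outside $[-C'n,C'n]$ is at most one. Reversing the steps and changing the signs of the $s_i$ shows that $z_n$ is even. Concatenation preserves (7.1). So if $\Theta(c)>1$, then along odd $n$,
$$z_{2n}(0)\ge\int z_n^2\ge\frac{(C^{-1}\Theta(c)^n-1)^2}{2C'n}\to\infty ,$$
and (7.2) is infinite.

Finally, $\log\Theta(c)=\lim_n\frac1n\log\langle\sqrt{w_c},\mathbf K_c^n\sqrt{w_c}\rangle$ is finite and convex, and tends to $-\infty$ as $c\to\infty$. It is therefore continuous and strictly decreasing. The abscissa of convergence of (7.2) is $c_2$, so $c_2$ is the unique root of $\Theta=1$.

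**The quartic oscillator.** Let $c=c_2$ and $P(x)=x^3/6+cx$. Then $w_c=e^{P(a)-P(b)}$ and $dt\,ds=(b-a)\,da\,db$. The positive eigenfunction of $\mathbf K_c$ has the form $\sqrt{w_c}\,y(b)$, where $y$ is bounded and
$$y(x)=\int_{-\infty}^xe^{P}Y,\qquad Y(a)=\int_a^\infty(b-a)e^{-P(b)}y(b)\,db .$$
Thus $(e^PY'')'=e^PY$, which says that $Y''+P'Y'-xY$ is constant. The decay at $+\infty$ shows that the constant is zero. So $\Psi=e^{P/2}Y$ is positive, decays rapidly at $+\infty$, and solves
$$\Psi''=\big(\tfrac14P'^2+\tfrac32x\big)\Psi .$$

By the Liouville–Green asymptotics [14, Ch. 6], as $x\to-\infty$ either $\Psi$ decays rapidly or $\Psi\asymp|x|^{-4}e^{-P/2}$. In the second case $Y\asymp|x|^{-4}e^{-P}$, so $y\asymp|x|^{-3}$. Integrating $Y''=e^{-P}y$ twice then gives $Y\asymp|x|^{-7}e^{-P}$, a contradiction.

Hence $\Psi$ is a positive square-integrable zero mode, and the lowest eigenvalue is zero. The potential is strictly increasing in $c\ge0$, which gives uniqueness. ∎
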